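\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pf}{\noindent{\bf Proof:\ \ }}
\newcommand{\cqd}{{\hfill $\rule{2mm}{2mm}$}\par\medskip}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cO{{\cal O}}
\def\cN{{\cal N}}
\def\cM{{\cal M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ap}{Ap}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}

\begin{document}

\title{The Values of Differentials and the Moduli Strata\\ of Plane Branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center} Abstract \end{center}

{\small We determine all the sets of values of K\"ahler differentials that occur in an arbitrary equisingularity class of plane branches, by a combinatorial rule that involves only the semigroup. We prove that each of the corresponding strata of Zariski's moduli space is an irreducible rational variety, the quotient of an aspherical hypersurface complement by a cyclic group, and we compute its dimension. As applications, we obtain a closed formula for the maximal Tjurina number of the class, show that its Tjurina numbers have no gaps, and list the classes where the Tjurina number is constant.}

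\section{Introduction}

Let $f\in\C\{X,Y\}$ define a singular plane branch, with Puiseux parametrization
\[
x=t^n,\qquad y=\sum_{j\geq\beta_1}a_jt^j,
\]
where $n<\beta_1<\cdots<\beta_g$ are the multiplicity and the characteristic exponents. Let $\cO=\C\{x,y\}\subset\C\{t\}$ be its local ring. The topological type of the branch is given by the semigroup $\Gamma=\langle v_0,\ldots,v_g\rangle$ of the orders of the nonzero elements of $\cO$, where $v_0=n$ and $v_1=\beta_1$. Its main discrete analytic invariant is the set of values of differentials
\[
\Lambda=\{\ord_t(Px'+Qy')+1;\ P,Q\in\cO,\ Px'+Qy'\neq0\}.
\]

Zariski \cite{Z} asked for a description of the set of analytic types with a given $\Gamma$. The basic result on this problem is the following.\smallskip

\noindent{\sc The Normal Form Theorem} (Hefez and Hernandes \cite[Theorem 2.1]{HH}). {\em If $\Lambda\subset\Gamma$, the branch is analytically equivalent to $(t^n,t^{\beta_1})$. Otherwise, with $\lambda=\min(\Lambda\setminus\Gamma)-n>\beta_1$, it is equivalent to a branch
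\begin{equation}\label{nf}
\Big(t^n,\ t^{\beta_1}+t^\lambda+\sum_{j>\lambda,\ j+n\notin\Lambda}a_jt^j\Big).
\end{equation}
Two such branches with the same $\Gamma$ and $\Lambda$, and coefficients $a_j$ and $a_j'$, are equivalent if and only if there is $\zeta\in\C$ with $\zeta^{\lambda-\beta_1}=1$ and $a_j=\zeta^{j-\beta_1}a'_j$ for all $j$.}\smallskip

Normal forms of this kind were later found for curves with two branches \cite{HHR} and for all reduced plane curves \cite{HR}. These results take $\Lambda$ as given. They do not say which sets $\Lambda$ occur. Nor do they describe the set $\cN_{\Gamma,\Lambda}$ of the parametrizations (\ref{nf}) that actually have the invariants $\Gamma$ and $\Lambda$, which is a priori just a constructible set. Our purpose is to answer both questions for every equisingularity class of branches.

For $g=1$, the possible sets $\Lambda$ are known from the work of Delorme \cite{D} and of Alberich-Carrami\~nana, Almir\'on and Moyano-Fern\'andez \cite{AAM}. For arbitrary $g$, Fortuny Ayuso and Rib\'on compute the generic $\Lambda$ of a class \cite{FR1}. In \cite{FR2} they compute the set $\Lambda$ of a given branch from its coefficients, taken one at a time, and attach to the branch the singular directions at which the values of differentials jump. The part of $\Lambda$ coming from the semiroots is studied in \cite{AH,Ab}.

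To state our answer we need some standard facts (cf. \cite[Chapter II]{Z}). Put $e_i=\gcd(v_0,\ldots,v_i)$, $n_i=e_{i-1}/e_i$, $N_i=n/e_i$, $\Gamma_i=\langle v_0,\ldots,v_i\rangle$ and
\[
A_i=\sum_{l=1}^i(n_l-1)v_l,\qquad A=A_g .
\]
Every integer is written uniquely as $\alpha_0n+\sum_{l\geq1}\alpha_lv_l$ with $0\leq\alpha_l<n_l$ for $l\geq 1$, and it belongs to $\Gamma$ if and only if $\alpha_0\geq0$. In particular, $\Gamma_i=\Gamma\cap e_i\Z$. If $\mu$ is the Milnor number, then
\begin{equation}\label{basic}
v_i=A_{i-1}+\beta_i,\qquad A=\mu+n-1,\qquad d\in\Gamma\iff A-d\notin n+\Gamma .
\end{equation}

The {\em level} of an integer $j\geq\beta_1$ is the number $i$ of characteristic exponents smaller than $j$. If $j$ is not characteristic, we call it {\em free} when $e_i$ divides $j$, and {\em forbidden} otherwise. So the branches with semigroup $\Gamma$ are those with $a_j\neq0$ for $j$ characteristic and $a_j=0$ for $j$ forbidden.

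We regard a set of integers as a graph, by joining two elements when their difference is in $\Gamma$. A {\em $\Gamma$-chain} is a sequence of sets $\Lambda_j$, $j\geq\beta_1$, built as follows. Start with $\Lambda_{\beta_1}=n+\Gamma$. Given $\Lambda_j$, put
\begin{equation}\label{rule}
U_j=\{d\in\Z;\ d\notin\Lambda_j,\ A+j-d\notin\Lambda_j\},\qquad \Lambda_{j+1}=\Lambda_j\cup(U_j\setminus V_j),
\end{equation}
where $V_j$ is chosen according to the type of $j$:\smallskip

\noindent a) if $j$ is characteristic, $V_j=\emptyset$;

\noindent b) if $j$ is forbidden, $V_j=U_j$;

\noindent c) if $j$ is free, $V_j$ is either empty or any one connected component of $U_j$.\smallskip

\noindent Since $n+\Gamma$ contains all integers greater than $A$, we have $U_j\subset[j,A]$. Hence the chain is constant from $\Lambda_{A+1}$ on.

We will prove that the sets $\Lambda$ of the branches with semigroup $\Gamma$ are exactly the last terms of the $\Gamma$-chains, each arising from a single chain (Theorem \ref{main}). The chain also describes the stratum: $\cN_{\Gamma,\Lambda}$ is an iterated fibration in punctured affine lines, so it is smooth, irreducible and rational (Theorem \ref{moduli}). For reducible curves, in contrast, the strata may have any stable birational type defined over $\mathbb Q$ (Proposition \ref{reducible}).

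We then turn to the Tjurina number $\tau$. Its minimum $\tau_{\min}$ in a class was computed in \cite{ABM,GH}; for $g=1$ see also \cite{BGM}. In the other direction, Abreu and Hernandes \cite{AH} proved that $\tau\leq\mu-\frac{3n_g-2}{4}\mu_{g-1}$, where $\mu_{g-1}$ is the Milnor number of the last semiroot. We show in Theorem \ref{tau} that the exact maximum is
\[
\tau_{\max}=\mu-(n_g-1)\mu_{g-1}-(n_g-2)(N_{g-1}-1),
\]
and that every integer between $\tau_{\min}$ and $\tau_{\max}$ occurs. Corollary \ref{constant} settles, for branches, the problem of finding the classes with constant $\tau$, discussed in \cite{AlH}.

The method is to filter the differentials $P\,dX+Q\,dY$ by the difference between their value and the order of $Q$. At the $j$-th step, each $d\in U_j$ enters $\Lambda$ unless $a_j$ takes one special value. The difficulty is to know when two special values coincide, since such coincidences could impose arbitrary equations on the earlier coefficients. We show that they coincide precisely along the connected components of $U_j$, whatever the branch. This comes from a numerical constraint satisfied by plane curves (Lemma \ref{window}) and from the combinatorial result of the next section.

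\section{Sparse Pairs of Semimodules}

Let $0\leq i\leq g$. By a {\em $\Gamma_i$-semimodule} we mean a nonempty set $\Delta\subset\Z$, bounded below and contained in one coset of $e_i\Z$, with $\Delta+\Gamma_i\subset\Delta$. Its Ap\'ery set $\Ap(\Delta)=\Delta\setminus(\Delta+n)$ consists of the least elements of $\Delta$ in the $N_i$ residue classes modulo $n$ of that coset. Let $m(\Delta)$ and $T(\Delta)$ be the least and the greatest elements of $\Ap(\Delta)$. Then $T(\Delta)-n$ is the greatest element of the coset outside $\Delta$.

The set $\Ap(\Gamma_i)$ consists of the sums $\sum_{l=1}^i\alpha_lv_l$ with $0\leq\alpha_l<n_l$. It is invariant under $\alpha\mapsto A_i-\alpha$ and, by (\ref{basic}), two consecutive elements of it differ by one of $\beta_1,\ldots,\beta_i$. As $\Delta$ contains $m(\Delta)+\Gamma_i$, we have
\begin{equation}\label{width}
T(\Delta)\leq m(\Delta)+A_i .
\end{equation}

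An ordered pair $(\Delta,\Delta')$ of $\Gamma_i$-semimodules in the same coset will be called {\em sparse} if, for all $s\in\Z$ and $1\leq l\leq i$,
\begin{equation}\label{sparse}
\#\big(\Ap(\Delta)\cap[s,s+v_l)\big)+\#\big(\Ap(\Delta')\cap(s,s+v_l]\big)\leq 2N_{l-1}.
\end{equation}
It is essential that the two intervals are closed at opposite ends.

\begin{proposition}\label{connected}
Let $(\Delta,\Delta')$ be a sparse pair of $\Gamma_i$-semimodules. If $U=\Delta\setminus\Delta'$ is not empty, then it is connected and contains $m(\Delta)$ and $T(\Delta')-n$.
\end{proposition}
\pf Let $\Delta^*$ be the set of negatives of the elements of the coset that are not in $\Delta$. It is a $\Gamma_i$-semimodule with $\Ap(\Delta^*)=n-\Ap(\Delta)$. The pair $(\Delta'^*,\Delta^*)$ is sparse, $\Delta'^*\setminus\Delta^*=-U$ and $m(\Delta'^*)=n-T(\Delta')$. So it is enough to prove, for all sparse pairs, that every component of $U$ contains $m(\Delta)$. We use induction on $i$, the case $i=0$ being clear.

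Let $i\geq1$ and write $v=v_i$, $N=N_{i-1}$ and $A'=A_{i-1}$, so that $v=A'+\beta_i$. Split $\Delta$, $\Delta'$ and $U$ according to the residues modulo $e_{i-1}$ into {\em layers} $\Delta_k$, $\Delta'_k$ and $U_k=\Delta_k\setminus\Delta'_k$. We index them by $k\in\Z/n_i\Z$ in such a way that $\Delta_k+v\subset\Delta_{k+1}$ and $m(\Delta)\in\Delta_0$. Put $m_k=m(\Delta_k)$; these numbers are distinct. Each $(\Delta_k,\Delta'_k)$ is a sparse pair of $\Gamma_{i-1}$-semimodules. By induction, a nonempty $U_k$ is connected and contains $m_k$ and $T(\Delta'_k)-n$.

Suppose that a component of $U$ does not contain $m_0$. It is a union of nonempty layers $U_k$ with $1\leq k<n_i$. Let $U_p,\ldots,U_r$ be a maximal run of consecutive ones among them. If $d\in\Delta$ and $d+v\notin\Delta'$, then $d$ and $d+v$ are adjacent elements of $U$. Hence maximality gives
\begin{equation}\label{ends}
\Delta_{p-1}+v\subset\Delta'_p,\qquad \Delta_r+v\subset\Delta'_{r+1}.
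\end{equation}
Put $T=T(\Delta'_p)$. We know that $T-n\in\Delta_p$ and that $m_r\notin\Delta'$. We will find $s$ that violates (\ref{sparse}) for $l=i$.

Given $s$ and a layer $D$ of $\Delta$, let $\lo(D)$ and $\hi(D)$ be the numbers of elements of $\Ap(D)$ that are $<s$ and $<s+v$, respectively. For a layer of $\Delta'$, define them with $\leq$ in place of $<$. Call $\hi(D)-\lo(D)\geq 0$ the {\em weight} of $D$. By (\ref{sparse}), the total weight of the $2n_i$ layers is at most $2N$. By (\ref{width}),
\begin{equation}\label{full}
m(D)\leq s\ \Longrightarrow\ \hi(D)=N.
\end{equation}

A {\em path} is a sequence $D_1,\ldots,D_h$ of distinct layers, $h\geq1$, in which each step has one of the forms $(\Delta_k,\Delta_{k+1})$, $(\Delta'_k,\Delta'_{k+1})$ or $(\Delta_{p-1},\Delta'_p)$. Then $D_k+v\subset D_{k+1}$, and counting residue classes modulo $n$ we get $\lo(D_k)\leq\hi(D_{k+1})$. The weight of the path, that is, the sum of the weights of its layers, is
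\begin{equation}\label{path}
\hi(D_1)-\lo(D_h)+\sum_{k<h}\big(\hi(D_{k+1})-\lo(D_k)\big).
\end{equation}
It has the following properties:\smallskip

\noindent A) If $\hi(D_1)=N$ and $\lo(D_h)=0$, the weight is at least $N$.

\noindent B) If $\hi(D_1)>0$ and $\lo(D_h)<N$, the weight is at least $1$.\smallskip

\noindent The first follows from (\ref{path}). For the second, suppose that all the weights vanish. Then $\lo(D_1)>0$, so $\lo(D_1)=\hi(D_1)=N$ by (\ref{full}). This forces $\lo(D_2)=\hi(D_2)=N$, and so on up to $\lo(D_h)=N$, a contradiction.

In each of the four cases below we exhibit disjoint paths of total weight at least $2N+1$.\smallskip

\noindent Case 1) $m_{p-1}>\min\{m_p,m_r\}$. Take $s=\min\{m_{p-1},m_r\}$. By (\ref{full}) and A), the path $\Delta_0,\ldots,\Delta_{p-1}$ has weight at least $N$. The same holds for the layer $\Delta_r$ if $s=m_r$, and for the path $\Delta_p,\ldots,\Delta_r$ if $s=m_{p-1}$, since then $m_p<s$. By (\ref{ends}), some layer of $\Delta'$ contains $s+v$ and so has $\hi>0$. Also $\lo(\Delta'_r)<N$, because $m_r\geq s$ and $m_r\notin\Delta'$. By B), the path in $\Delta'$ from that layer to $\Delta'_r$ has positive weight.\smallskip

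In the remaining cases, $m_{p-1}<\min\{m_p,m_r\}$.\smallskip

\noindent Case 2) $m_r+v<T$. Take $s=m_r$. The layer $\Delta_r$ has weight $N$. The path $\Delta_{p-1},\Delta'_p$ has weight at least $N$, because $m_{p-1}<s$ and $m(\Delta'_p)\geq T-A'>s$. Finally, $s+v\in\Delta'_{r+1}$ and $T(\Delta'_{p-1})\geq T-v>s$. So B) applies to the path $\Delta'_{r+1},\ldots,\Delta'_{p-1}$, which passes through the index $0$ and avoids $\Delta'_p$.\smallskip

\noindent Case 3) $T(\Delta_{p-1})<T\leq m_r+v$. Take $s=T-v$. The layer $\Delta'_p$ has weight $N$. In the path $\Delta_{p-1},\ldots,\Delta_r$ we have $\hi(\Delta_{p-1})=N$ and $\lo(\Delta_r)=0$. The residue class of $T$ contains an element of $\Delta_p$ smaller than $T$, namely $T-n$. It contains no such element of $\Delta_{p-1}+v$, by (\ref{ends}). Hence $\hi(\Delta_p)>\lo(\Delta_{p-1})$, and by (\ref{path}) this path has weight at least $N+1$.\smallskip

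\noindent Case 4) $T\leq T(\Delta_{p-1})$. Take $s=m_{p-1}$, so that $\Delta_{p-1}$ has weight $N$. Since $s<m_p<T\leq s+A'$, the number $\sigma=s+A'-T$ lies in $[0,A')$. Let $\alpha\in\Ap(\Gamma_{i-1})$.

The element of $\Ap(\Delta'_p)$ congruent to $T-A'+\alpha$ is at least $T-A'+\alpha$, because $T-n\notin\Delta'$ and $A'-\alpha\in\Gamma_{i-1}$. It is also at most $T$. So it lies in $(s,s+v]$ if $\alpha>\sigma$.

The element of $\Ap(\Delta_p)$ congruent to $m_p+\alpha$ lies between $m_p$ and $m_p+\alpha$. So it lies in $[s,s+v)$ if $\alpha\leq\sigma+\beta_i=s+v-T$.

Every $\alpha$ satisfies one of these two inequalities, and the least $\alpha>\sigma$ satisfies both. Thus the weights of $\Delta_p$ and $\Delta'_p$ add up to at least $N+1$.
\cqd

\section{Slopes of Differentials}

We denote by $f_1=Y,f_2,\ldots,f_g$ the semiroots of the branch: $f_l$ is the minimal polynomial over $\C\{X\}$ of $\sum_{j<\beta_l}a_jt^j$. It is a Weierstrass polynomial of degree $N_{l-1}$ in $Y$, and $\ord f_l(x,y)=v_l$ (cf. \cite{Z}).

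Let $E$ be the free module $\cO\,dX\oplus\cO\,dY$ and put $z=ty'$. For a nonzero $\omega=P\,dX+Q\,dY\in E$, write
\[
[\omega]=nxP+zQ,
\]
and call $\ord[\omega]-\ord Q\in\Z\cup\{\pm\infty\}$ the {\em slope} of $\omega$. For $j\geq\beta_1$, define
\[
\Lambda_j=\{\ord[\omega];\ \omega\ \text{has slope}<j\},\qquad
B_j=\{\ord Q;\ \omega\ \text{has slope}\geq j\}.
\]
These are $\Gamma$-semimodules. The sets $\Lambda_j$ increase from $\Lambda_{\beta_1}=n+\Gamma$, and their union is $\Lambda$. The sets $B_j\subset\Gamma$ decrease. The comparison between $\ord[\omega]$ and $\ord Q$ is already present in \cite{AH} and, as contact with invariant curves, in \cite{FR2}.

The definitions make sense for any $z\in\C\{t\}$, and we prove the next two lemmas in that generality. For a fixed $j$, put
\begin{equation}\label{rho}
\rho(\omega)=\min\{\ord[\omega],\ \ord Q+j-\tfrac12\},\qquad E_s=\{\omega\in E;\ \rho(\omega)>s\}.
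\end{equation}
The set of finite values of $\rho$ is $S=\Lambda_j\cup(B_j+j-\frac12)$. Two forms with the same $\rho$ have a nontrivial linear combination with greater $\rho$, so $\dim E_s/E_{s'}=\#(S\cap(s,s'])$ for $s<s'$. The map $\omega\mapsto([\omega],Q)$ embeds $E$ in $\C\{t\}^2$ with finite codimension. For a large integer $L$, it identifies $E_L$ with $t^{L+1}\C\{t\}\oplus t^{L-j+1}\C\{t\}$.

The first lemma is a filtered form of the duality between differentials and logarithmic residues \cite{P}. The symmetry of the sets $U_j$ that results from it is analogous to Iarrobino's symmetric decomposition \cite{I}.

\begin{lemma}\label{duality}
For $q\in\Z$, we have $q\in B_j$ if and only if $A-q\notin\Lambda_j$.
\end{lemma}
\pf Let $\omega$ have slope $\geq j$, with $\ord Q=q$, and let $\omega_1=P_1dX+Q_1dY$ have slope $<j$, with $\ord[\omega_1]=d$. Then
\[
Q[\omega_1]-Q_1[\omega]=nx(P_1Q-PQ_1)
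\]
has order $q+d$. So $q+d\in n+\Gamma$, and $q+d\neq A$. This proves one implication. By (\ref{basic}), it also shows that $d\mapsto A-d$ maps $\Lambda_j\setminus(n+\Gamma)$ into $\Gamma\setminus B_j$, and it remains to see that these sets have the same cardinality.

Compute $\dim E/E_L$ for $L$ large, first by means of $S$ and then by means of the exact sequence $0\to\cO\,dX\to E\to\cO\to0$. We get
\begin{multline*}
\#\{d\in\Lambda_j;\ d\leq L\}+\#\{q\in B_j;\ q\leq L-j\}\\
=\#\{d\in n+\Gamma;\ d\leq L\}+\#\{q\in\Gamma;\ q\leq L-j\},
\end{multline*}
which is the required equality.
\cqd

The second lemma is where we use that the curve is plane. As in Ap\'ery's description of $\Gamma$ \cite{Ap}, the point is that $\cO/x\cO=\C[Y]/(Y^n)$.

\begin{lemma}\label{window}
The pair $(B_j+j-1,\ \Lambda_j)$ is sparse.
\end{lemma}
\pf Let $\bar E_s=E_s/xE_{s-n}$ be the image of $E_s$ in $E/xE$. Its dimension is the number of elements of $S\setminus(S+n)$ that are greater than $s$. Therefore the left side of (\ref{sparse}) equals $\dim\bar E_s/\bar E_{s+v_l}$.

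We have $f_lE_s\subset E_{s+v_l}$ and $f_l\equiv Y^{N_{l-1}}$ modulo $X$, so $Y^{N_{l-1}}\bar E_s\subset\bar E_{s+v_l}$. Now $\bar E_s$ is a $\C[Y]$-submodule of $(\C[Y]/(Y^n))^2$, and so it is generated by two elements. Hence $\dim\bar E_s/Y^{N_{l-1}}\bar E_s\leq2N_{l-1}$.
\cqd

We return to $z=ty'$. By Lemma \ref{duality}, the set $U_j$ given by (\ref{rule}) is
\[
U_j=(B_j+j)\setminus\Lambda_j .
\]
For $d\in U_j$, choose a form $\omega$ with $Q=t^{d-j}+\cdots$ and $\ord[\omega]\geq d$, and let $c_j(d)$ be the coefficient of $t^d$ in $[\omega]$. If two choices gave different coefficients, their difference would show that $d\in\Lambda_j$. So we have a well defined function $c_j\colon U_j\to\C$. Put $V_j=c_j^{-1}(0)$.

\begin{proposition}\label{fibers}
For every $j\geq\beta_1$:
\begin{enumerate}
\item[\rm (a)] $\Lambda_{j+1}=\Lambda_j\cup(U_j\setminus V_j)$ and $V_j=(B_{j+1}+j)\setminus\Lambda_{j+1}$;
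\item[\rm (b)] the nonempty fibers of $c_j$ are exactly the connected components of $U_j$;
\item[\rm (c)] if $V_j\neq\emptyset$, then $\min V_j\notin\Lambda$.
\end{enumerate}
\end{proposition}
\pf (a) The elements of $\Lambda_{j+1}\setminus\Lambda_j$ are the values $d\notin\Lambda_j$ of the forms of slope exactly $j$, that is, the $d\in U_j$ with $c_j(d)\neq0$. Moreover, an element $d\in U_j$ has $c_j(d)=0$ if and only if $d-j\in B_{j+1}$. This gives both formulas.

(b) If $d$ and $d+\gamma$ are in $U_j$, with $\gamma\in\Gamma$, we multiply $\omega$ by an element $t^\gamma+\cdots$ of $\cO$ and get $c_j(d+\gamma)=c_j(d)$. So $c_j$ is constant on each component. By (a), Lemma \ref{window} for $j+1$, and Proposition \ref{connected}, the fiber $c_j^{-1}(0)$ is empty or connected. This argument is valid for any $z$. Replacing $z$ by $z-\theta t^j$, with $\theta\in\C$, leaves $\Lambda_j$ and $B_j$ unchanged and replaces $c_j$ by $c_j-\theta$. Hence every fiber is empty or connected.

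(c) Proposition \ref{connected} also gives $\min V_j=\min B_{j+1}+j$. This number is not in $\Lambda_{j+1}$. The elements added at a later step $k>j$ belong to $B_k+k$, so they are greater than it.
\cqd

\section{Normal Forms}

We now study how $c_j$ depends on the coefficients of the parametrization. The expansion in semiroots that we use, and the treatment of one coefficient at a time, are close to the construction in \cite{FR2}. We give a direct proof based on Lagrange interpolation.

Fix $j\geq\beta_1$, of level $i$, and let $\eta=\sum_{k<j}a_kt^k\in\C[t^{e_i}]$. Let $E^0\subset E$ consist of the forms whose coefficients $P,Q\in\C\{X\}[Y]$ have degree less than $N_i$ in $Y$. For such a form, put
\[
[\omega]_\eta=nxP(x,\eta)+t\eta'Q(x,\eta)\in\C\{t^{e_i}\}.
\]
Since $\eta$ has degree $N_i$ over $\C\{x\}$, we have $Q(x,\eta)\neq0$ if $Q\neq0$.

\begin{lemma}\label{lagrange}
Let $\omega\in E^0$ with $Q(x,\eta)=t^q+\cdots$. Then $Q(x,y)=t^q+\cdots$ and
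\[
[\omega]=[\omega]_\eta\,(1+O(t))+\kappa\,a_jt^{q+j}+O(t^{q+j+1}),
\]
where $\kappa$ is a positive integer that depends only on $\Gamma$, $j$ and $q$. If $Q=0$, then $[\omega]=[\omega]_\eta\,(1+O(t))$.
\end{lemma}
\pf For $0\leq l\leq i$, let $G_l$ be the group of $e_l$-th roots of unity modulo the $e_i$-th roots of unity. The $N_i$ conjugates of $\eta$ are $\eta_\zeta=\eta(\zeta t)$, $\zeta\in G_0$, and $\ord(\eta-\eta_\zeta)=\beta_l$ for $\zeta\in G_{l-1}\setminus G_l$. Put $\delta=y-\eta=a_jt^j+\cdots$ and $\pi=\ord\prod_{\zeta\neq1}(\eta-\eta_\zeta)\in e_i\Z$. Since $j>\beta_l$ for $1\leq l\leq i$, the Lagrange factors $L_\zeta=\prod_{\xi\neq\zeta}(y-\eta_\xi)/(\eta_\zeta-\eta_\xi)$ satisfy
\[
L_1=1+O(t),\qquad L_\zeta=\frac{\zeta^{-\pi}\,\delta}{\eta-\eta_\zeta}\,(1+O(t))=O(t)\quad\text{for }\zeta\neq1 .
\]
Interpolating $P$ and $Q$, we obtain $Q(x,y)=\sum_\zeta L_\zeta Q(x,\eta_\zeta)=t^q+\cdots$ and
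\[
[\omega]=\sum_\zeta L_\zeta\,[\omega]_\eta(\zeta t)+\sum_\zeta L_\zeta\,Q(x,\eta_\zeta)\,t(y-\eta_\zeta)' .
\]
The first sum is $[\omega]_\eta(1+O(t))$. The second is zero if $Q=0$. Otherwise it is $\kappa a_jt^{q+j}+O(t^{q+j+1})$, where
\[
\kappa=\sum_{\zeta\in G_0}\zeta^{q-\pi}u(\zeta),\qquad u(1)=j,\quad u(\zeta)=\ord(\eta-\eta_\zeta)\ \text{ for }\zeta\neq1 .
\]
If $i=0$, then $\kappa=j$. If $i\geq1$, the function $u$ is the linear combination of the characteristic functions of $G_0\supset\cdots\supset G_i=\{1\}$ with the positive coefficients $\beta_1,\ \beta_2-\beta_1,\ \ldots,\ \beta_i-\beta_{i-1},\ j-\beta_i$. The sum of a character over a subgroup is a nonnegative integer, and over $G_i$ it is $1$. So $\kappa$ is a positive integer.
\cqd

In particular, a polynomial of degree less than $N_i$ in $Y$ has the same order on $y$ and on $\eta$. Taking $j=\beta_l$ we get
\begin{equation}\label{polar}
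\ord\frac{\partial f_l}{\partial Y}(x,y)=v_l-\beta_l=A_{l-1}.
\end{equation}

Let $\Sigma_j$ be the variety of the tuples $(a_k)_{\beta_1\leq k<j}$ with $a_k\neq0$ for $k$ characteristic and $a_k=0$ for $k$ forbidden. Let $H_i$ be the set of sums $\sum_{l>i}\alpha_lv_l$ with $0\leq\alpha_l<n_l$. It is a complete system of residues modulo $e_i$.

\begin{proposition}\label{dependence}
Let $j\geq\beta_1$ have level $i$, and consider the branches with semigroup $\Gamma$.
\begin{enumerate}
\item[\rm (a)] The sets $\Lambda_j$ and $B_j$ depend only on the point $(a_k)_{k<j}\in\Sigma_j$. We have $\Lambda_j=H_i+\Lambda_j^0$ and $B_j=H_i+B_j^0$, where $\Lambda^0_j=\Lambda_j\cap e_i\Z$ and $B^0_j=B_j\cap e_i\Z$. Each element of $\Lambda_j^0$ is the order of some $[\omega]_\eta$.
\item[\rm (b)] For $d\in U_j$, we have $c_j(d)=p_d+\kappa_da_j$. Here $\kappa_d>0$ depends only on $\Gamma$, $j$ and $d$, and $p_d$ depends only on $(a_k)_{k<j}$. If $j$ is not free, then $p_d=0$.
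\item[\rm (c)] The function $p_d$ is regular on every locally closed subvariety of $\Sigma_j$ on which $\Lambda_j$ is constant and $d\in U_j$.
\end{enumerate}
\end{proposition}
\pf (a) By Lemma \ref{lagrange}, the function $\rho$ of (\ref{rho}) is given on $E^0$ by
\[
\rho(\omega)=\min\{\ord[\omega]_\eta,\ \ord Q(x,\eta)+j-\tfrac12\}.
\]
So its restriction to $E^0$ depends only on $\eta$, and its finite values there lie in $e_i\Z\cup(e_i\Z+j-\frac12)$.

Let $h$ run over the products $\prod_{l>i}f_l^{\alpha_l}$ with $0\leq\alpha_l<n_l$. The polynomials $Y^kh$, $0\leq k<N_i$, are monic of degrees $0,\ldots,n-1$. Hence every element of $E$ is a sum $\sum_hh\,\omega_h$ with $\omega_h\in E^0$. The orders of the products $h$ are the elements of $H_i$, so the nonzero terms of this sum have distinct values of $\rho$. Thus the set of values of $\rho$ on $E$ is the sum of $H_i$ and its set of values on $E^0$. This proves (a).

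(b) Write $d-j=\ord h+q$ with $q\in B_j^0$. Choose $\omega\in E^0$, depending only on $\eta$, such that
\begin{equation}\label{system}
[\omega]_\eta\equiv0 \bmod t^{q+j},\qquad Q(x,\eta)\equiv t^q\bmod t^{q+1}.
\end{equation}
We may compute $c_j(d)$ with a scalar multiple of $h\omega$. Lemma \ref{lagrange} then gives the formula, with $p_d$ the coefficient of $t^{q+j}$ in $[\omega]_\eta$. This coefficient is zero unless $e_i$ divides $j$.

(c) In (\ref{system}) we may take $P$ and $Q$ of degree at most $q+j$ in $X$. We get a finite linear system whose entries are polynomials in $(a_k)_{k<j}$. It is solvable at each point of the subvariety. Its rank is the number of values of $\rho$ on $E^0$ smaller than $q+j$, which is determined by $\Lambda_j$, in view of (a) and Lemma \ref{duality}. The rank being constant, Cramer's rule gives regular solutions locally in the Zariski topology. So $p_d$ is regular.
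\cqd

Let us call {\em tower} a variety obtained from a point by finitely many steps of the form
\[
Z\ \longmapsto\ \{(\xi,a)\in Z\times\C;\ a\neq\theta_1(\xi),\ldots,\theta_k(\xi)\},
\]
where $k\geq0$ and the $\theta_l$ are regular functions on $Z$ with pairwise distinct values at every point. A tower is the complement of a (possibly empty) hypersurface in an affine space. Each step is a topologically locally trivial fibration whose fiber is $\C$ minus $k$ points, so a tower is aspherical.

Let $\Sigma_{\Gamma,\Lambda}\subset\Sigma_{A+1}$ be the set of coefficients of the branches with invariants $\Gamma$ and $\Lambda$. We can now prove the main result.

\begin{theorem}\label{main}{\sc (Values of differentials)}
Let $\Gamma$ be the semigroup of a singular plane branch. The map $(\Lambda_j)_j\mapsto\Lambda_{A+1}$ is a bijection from the $\Gamma$-chains onto the sets of values of differentials of the branches with semigroup $\Gamma$.

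For each such set $\Lambda$, the stratum $\Sigma_{\Gamma,\Lambda}$ is locally closed. The coordinates $a_j$, for $j\leq A$ not forbidden and with $V_j=\emptyset$, map it isomorphically onto a tower.
\end{theorem}
\pf Consider a branch with semigroup $\Gamma$. By Proposition \ref{dependence}(b), $c_j$ vanishes nowhere if $j$ is characteristic, and everywhere if $j$ is forbidden. Together with Proposition \ref{fibers}, this shows that the sets $\Lambda_j$ of the branch form a $\Gamma$-chain. Its last term is $\Lambda$.

Conversely, fix a $\Gamma$-chain. Let $Z_j\subset\Sigma_j$ be the set of points whose branches have the prescribed $\Lambda_k$ for all $k\leq j$; this makes sense by Proposition \ref{dependence}(a). The set $Z_{\beta_1}$ is a point. Suppose that $Z_j$ is locally closed and isomorphic to a tower.

If $j$ is characteristic, then $Z_{j+1}=Z_j\times\C^*$. If $j$ is forbidden, then $Z_{j+1}=Z_j\times\{0\}$. Let $j$ be free and choose $d_1,\ldots,d_k$, one in each component of $U_j$. The functions $\theta_l=-p_{d_l}/\kappa_{d_l}$ are regular on $Z_j$, and $c_j$ vanishes on the component of $d_l$ if and only if $a_j=\theta_l$. If two of them had the same value at a point of $Z_j$, we could take this value as $a_j$ and obtain a branch for which $c_j$ vanishes on two components. This contradicts Proposition \ref{fibers}(b). So the $\theta_l$ are pairwise distinct at every point.

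If $V_j=\emptyset$, then $Z_{j+1}$ is the complement of the graphs of the $\theta_l$ in $Z_j\times\C$. If $V_j$ is the component of $d_l$, then $Z_{j+1}$ is the whole graph of $\theta_l$, which is isomorphic to $Z_j$. By induction, $Z_{A+1}$ is a tower in the stated coordinates. In particular, it is not empty, and the chain comes from a branch.

Finally, suppose that two chains, with last terms $\Lambda$ and $\Lambda'$, first make different choices $V_j\neq V'_j$ at the step $j$. We may assume that $V_j\neq\emptyset$. Then $\min V_j\in U_j\setminus V_j'\subset\Lambda'$, whereas $\min V_j\notin\Lambda$ by Proposition \ref{fibers}(c). Hence $\Lambda$ determines its chain, and $\Sigma_{\Gamma,\Lambda}=Z_{A+1}$.
\cqd

Let $\cM_{\Gamma,\Lambda}$ be the set of analytic types with invariants $\Gamma$ and $\Lambda$. It is a point if $\Lambda\subset\Gamma$. Otherwise, the Normal Form Theorem identifies it with the quotient of $\cN_{\Gamma,\Lambda}$ by the group of $(\lambda-\beta_1)$-th roots of unity.

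\begin{theorem}\label{moduli}{\sc (Structure of the strata)}
Let $\Lambda\not\subset\Gamma$ be the last term of a $\Gamma$-chain, let $\lambda=\min(\Lambda\setminus\Gamma)-n$, and put
\[
J=\{j>\lambda;\ j\ \text{is not forbidden},\ j+n\notin\Lambda,\ V_j=\emptyset\}.
\]
The coefficients $(a_j)_{j\in J}$ map $\cN_{\Gamma,\Lambda}$ isomorphically onto a tower in $\C^J$. Consequently, $\cM_{\Gamma,\Lambda}$ is an irreducible rational affine variety of dimension $\#J$, with at most cyclic quotient singularities.
\end{theorem}
\pf By Theorem \ref{main} and the Normal Form Theorem, there is a branch in $\cN_{\Gamma,\Lambda}$, and we fix one. The set $\cN_{\Gamma,\Lambda}$ is cut out of $\Sigma_{\Gamma,\Lambda}$ by prescribing the coefficients $a_j$, $j\leq\lambda$, to be those of this branch, and by imposing $a_j=0$ when $j>\lambda$ and $j+n\in\Lambda$. Such a $j$ is not characteristic, since our branch exists. We claim that $U_j=\emptyset$ if it is free.

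At the step $\lambda$ we have $\eta=t^{\beta_1}$, so all the orders $\ord[\omega]_\eta$ are in $\Gamma$. Hence $\Lambda_\lambda\subset\Gamma$, by Proposition \ref{dependence}(a). The form $nX\,dY-\beta_1Y\,dX$ has $\ord Q=n$ and value $n+\lambda\notin\Gamma$. Thus $n+\lambda\in U_\lambda$ and $c_\lambda(n+\lambda)\neq0$, so $n\notin B_{\lambda+1}$. Then also $0\notin B_{\lambda+1}$, and all the elements of $B_j$ are greater than $n$. It follows that a form of value $j+n$ has slope less than $j$, that is, $j+n\in\Lambda_j$.

Let $i$ be the level of $j$ and suppose that $U_j\neq\emptyset$. Since $e_i$ divides $j$, Proposition \ref{dependence}(a) provides an element $d\in U_j\cap e_i\Z$. We have $A+j-d\notin\Lambda_j$ and $j+n+\Gamma\subset\Lambda_j$, so $d\in\Gamma$ by (\ref{basic}). Therefore $d$ is a nonzero element of $\Gamma_i$. But $v_0\in\Lambda_j$, and for $1\leq l\leq i$ the form $df_l$ has value $v_l$ and slope $\beta_l<j$, by (\ref{polar}). So $d\in\Lambda_j$, a contradiction. The claim is proved.

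Now repeat the construction in the proof of Theorem \ref{main}, starting from the prescribed point of $Z_{\lambda+1}$. By the claim, the conditions $a_j=0$ only replace some steps $Z\times\C$ by $Z\times\{0\}$. We obtain a tower with coordinates $(a_j)_{j\in J}$.

The cyclic group acts diagonally on these coordinates. Its field of invariants is generated by a basis of the lattice of invariant Laurent monomials, so the quotient is rational.
\cqd

\section{Tjurina Numbers}

For a set $\Delta$, put $\ell(\Delta)=\#(\Delta\setminus(n+\Gamma))$. Berger's formula $\mu-\tau=\#(\Lambda\setminus\Gamma)$ (cf. \cite{B}) may be written as
\[
\tau=A-\ell(\Lambda).
\]
In this section we use the notation
\[
e=n_g=e_{g-1},\quad v=v_g,\quad w=f_g,\quad \Gamma'=\Gamma_{g-1},\quad A'=A_{g-1},\quad b=n+A'.
\]
So $b<v$ and, by (\ref{polar}), $b$ is the order of $Xw_Y$ on the branch. We write $R=\C\{X,Y\}$ and denote by $\nu'(h)$ the intersection multiplicity of $h\in R$ with $w$. We will show that the least value of $\ell(\Lambda)$ is $(e-1)b/e$.

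Put $B=B_{\beta_g+1}$ and $B^{(k)}=\{q\in e\Z;\ q+kv\in B\}\subset\Gamma'$, for $0\leq k<e$.

\begin{lemma}\label{last}
We have $\min B=b$, and $\min B^{(k)}=b$ for $k\leq e-2$. Moreover,
\[
\#(\Gamma'\setminus B^{(e-2)})+\#(\Gamma'\setminus B^{(e-1)})=b/e .
\]
\end{lemma}
\pf Let $\Lambda^0$ and $B^0$ be the sets of Proposition \ref{dependence}(a) for $j=\beta_g$. Here $H_{g-1}=\{0,v,\ldots,(e-1)v\}$ and $\min\Lambda^0=n$. Since $A=A'+(e-1)v$, Lemma \ref{duality} and (\ref{basic}) give, for $q\in e\Z$,
\begin{equation}\label{dual0}
q\in B^0\iff A'-q\notin\Lambda^0,\qquad q\in\Gamma'\iff A'-q\notin n+\Gamma'.
\end{equation}
From $\Lambda_{\beta_g+1}=\Lambda_{\beta_g}\cup(B_{\beta_g}+\beta_g)$ and Lemma \ref{duality} we get $B=B_{\beta_g}\cap(\Lambda_{\beta_g}-\beta_g)$. Thus $q\in B^{(k)}$ if and only if
\[
q\in B^0\quad\text{and}\quad q-A'+(k+1)v\in\Lambda_{\beta_g}.
\]
For $k\leq e-2$, the second condition means that $q\in A'+\Lambda^0$, and it implies the first one by (\ref{dual0}). For $k=e-1$, the first condition implies the second, because $q-A'+ev$ is then a multiple of $e$ greater than $A'$, and so belongs to $n+\Gamma'$. Hence $B^{(k)}=A'+\Lambda^0$ for $k\leq e-2$ and $B^{(e-1)}=B^0$. As $v>b$, this gives the minima.

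Let $r=\#(\Lambda^0\setminus(n+\Gamma'))$. By (\ref{dual0}), $\#(\Gamma'\setminus B^0)=r$. The inclusions $b+\Gamma'\subset A'+\Lambda^0\subset\Gamma'$ give $\#(\Gamma'\setminus(A'+\Lambda^0))=b/e-r$.
\cqd

\begin{lemma}\label{colon}
Let $I\subset R$ be an ideal of finite colength generated by two elements, with $w\notin I$. Then $(I:w)$ is generated by two elements and
\[
\dim R/(I+(w))\geq\min\{\nu'(h);\ h\in(I:w)\}.
\]
\end{lemma}
\pf The module $R/(I:w)$ embeds in the Gorenstein ring $R/I$, so it has a simple socle. By Serre's theorem, a Gorenstein ideal of codimension two in $R$ is a complete intersection \cite[Corollary 21.20]{E}. Write $(I:w)=(p_1,p_2)$ and $I=(h_1,h_2)$, where $(h_1,h_2)=(p_1,p_2)\Phi$ for a $2\times2$ matrix $\Phi$ over $R$.

By Cramer's rule and Gorenstein duality, $\det\Phi\in(I:(I:w))=I+(w)$. Adding $r_k(-p_2,p_1)^{\rm t}$ to the $k$-th column of $\Phi$, with $r_1,r_2\in R$, does not change $h_1,h_2$ and adds $r_2h_1-r_1h_2$ to $\det\Phi$. So we may assume that $w$ divides $\det\Phi$.

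Let $\cO'=R/(w)$ and let $\tilde\cO'$ be its normalization. Over the valuation ring $\tilde\cO'$, one row of $\Phi$ is a multiple of the other, say the second is $u$ times the first. Then $I\cO'\subset(p_1+up_2)\cO'$. Comparing colengths in $\tilde\cO'$, we get
\[
\dim\cO'/I\cO'\geq\nu'(p_1+up_2)\geq\min\{\nu'(p_1),\nu'(p_2)\}.
\]
\cqd

Let $\cal D$ be the $R$-module of the germs of $1$-forms whose pull-back to the branch is zero. By Saito's results \cite{S}, it is free of rank two, and the exterior product of the elements of any basis is a unit times $f\,dX\wedge dY$.

\begin{proposition}\label{bound}
Every branch with semigroup $\Gamma$ satisfies $\ell(\Lambda)\geq(e-1)b/e$. Equality can be reached by changing only the coefficients $a_j$ with $j>\beta_g$, in such a way that $b\in B_j$ for all $j$.
\end{proposition}
\pf Let $I\subset R$ be the ideal of the coefficients $Q$ of the forms in $\cal D$. It is generated by two elements, and the finite orders of its elements on the branch lie in $B$. Multiplication by $z$ gives $R/I\simeq(x\cO+z\cO)/x\cO$, so $\dim R/I=\ell(\Lambda)$. Put $I_k=(I:w^k)$.

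We claim that $\nu'(h)\geq b/e$ for $h\in I_k$ and $k\leq e-2$. Suppose not, and write $h=h_0+wh_1$ with $\deg_Yh_0<N_{g-1}$. By Lemma \ref{lagrange}, the order of $h_0$ on the branch is $e\nu'(h)<b<v$, so this is also the order of $h$. Since $hw^k\in I$, we get $e\nu'(h)\in B^{(k)}$, contrary to Lemma \ref{last}.

In particular, $I_k\neq R$ for $k\leq e-2$. Applying Lemma \ref{colon} successively to $I_0,\ldots,I_{e-3}$, we obtain
\[
\dim R/I_k-\dim R/I_{k+1}=\dim R/(I_k+(w))\geq b/e,\qquad 0\leq k\leq e-3 .
\]
No element of $I_{e-2}$ has order in $\Gamma'\setminus B^{(e-2)}$ or in $v+(\Gamma'\setminus B^{(e-1)})$. So $\dim R/I_{e-2}\geq b/e$, by Lemma \ref{last}. The sum of these inequalities is $\ell(\Lambda)\geq(e-1)b/e$.

For the second assertion, let $\eta=\sum_{j<\beta_g}a_jt^j$. Factoring $w$ over the conjugates of $\eta$, we find
\[
w(t^n,\eta+ut^{\beta_g})=t^vu\,(c+tG(t,u)),
\]
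where $c\neq0$ and $G$ is a polynomial. By the implicit function theorem, there is $u\in\C\{t\}$ with $u(0)=a_{\beta_g}$ for which this expression equals $ca_{\beta_g}t^v$. Replace $y$ by $\eta+ut^{\beta_g}$. Then $\cal D$ contains
\[
\omega=nX\,dw-vw\,dX,\quad\text{with}\quad P=nXw_X-vw,\quad Q=nXw_Y .
\]
Its slope is infinite and $\ord Q=b$, so $b\in B_j$ for all $j$. As $b=\min B$, the form $\omega$ is not in $(X,Y){\cal D}$. It is therefore part of a basis of $\cal D$, and $f\in(P,Q)$. Since $z=-nxP/Q$ on the branch,
\[
\ell(\Lambda)=\dim\,(P\cO+Q\cO)/Q\cO=b-\dim R/(P,Q).
\]
On each branch of the curve $Q=0$, the order of $P$ is at least that of $w$. Indeed, $P=-vw$ on $X=0$, and on a branch of $w_Y=0$ we have $dw=w_XdX$, so that $Xw_X$ and $w$ have the same order. Hence $\dim R/(P,Q)\geq\nu'(Q)=b/e$, and $\ell(\Lambda)\leq(e-1)b/e$.
\cqd

To pass from the extreme value to the intermediate ones, we attach to a $\Gamma$-chain the numbers
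\[
\psi_j(s)=\ell(\Lambda_j)+\#\{d\notin\Lambda_j;\ d\geq s\}+\#\{d\in B_j+j;\ d<s\},\qquad\Psi_j=\min_{s\in\Z}\psi_j(s).
\]
The definition is suggested by K\"onig's min-max formula for matchings. By Lemma \ref{duality}, $\Psi_j$ depends only on $j$ and $\Lambda_j$. Taking $s=A+1$, we see that $\Psi_{A+1}=\ell(\Lambda)$.

\begin{lemma}\label{potential}
We have $\Psi_j-1\leq\Psi_{j+1}\leq\Psi_j$. If $V_j=\emptyset$, then $\Psi_{j+1}=\Psi_j$.
\end{lemma}
\pf By Lemma \ref{duality} and Proposition \ref{fibers}(a), both $U_j$ and $V_j$ are invariant under $d\mapsto A+j-d$. So is $W=U_j\setminus V_j$. Hence $\Lambda_{j+1}=\Lambda_j\cup W$ and $B_{j+1}+j=(B_j+j)\setminus W$. It follows that $\psi_{j+1}(s)=\psi_j(s)-1$ if $s-1\in(B_j+j)\setminus W$, and that $\psi_{j+1}(s)=\psi_j(s)$ otherwise. This gives the inequalities.

If $W=U_j$, then in the first case $s-1\in(B_j+j)\cap\Lambda_j$. So $\psi_j(s)-1=\psi_j(s-1)\geq\Psi_j$, and the minimum does not change.
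\cqd

\begin{theorem}\label{tau}
The Tjurina numbers of the plane branches with semigroup $\Gamma$ form an interval of integers, whose greatest element is
\[
\tau_{\max}=\mu-(n_g-1)\mu_{g-1}-(n_g-2)(N_{g-1}-1).
\]
Here $\mu_{g-1}$ and $N_{g-1}$ are the Milnor number and the multiplicity of a branch with semigroup $\langle v_0/n_g,\ldots,v_{g-1}/n_g\rangle$.
\end{theorem}
\pf By Proposition \ref{bound}, $\tau_{\max}=A-(e-1)b/e$. This is the stated number, because $A=\mu+eN_{g-1}-1$ and $b/e=\mu_{g-1}+2N_{g-1}-1$.

Take any branch with semigroup $\Gamma$, with set of values $\Lambda$. Modify it as in Proposition \ref{bound}, and let $\Psi_k$ be the numbers attached to the chain of the modified branch. The two branches have the same $\Lambda_{\beta_g+1}$, so $\ell(\Lambda)\leq\Psi_{\beta_g+1}$ by Lemma \ref{potential}. By the same lemma, the numbers $\Psi_k$, $\beta_g<k\leq A+1$, take all the integer values from $\Psi_{\beta_g+1}$ down to $(e-1)b/e$.

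Given such a $k$, follow the chain of the modified branch up to $\Lambda_k$, and choose $V_j=\emptyset$ for $j\geq k$. This is a $\Gamma$-chain, since every $j>\beta_g$ is free. Its last term has $\ell=\Psi_k$, by Lemma \ref{potential}, and it comes from a branch, by Theorem \ref{main}. So all the integers between $A-\ell(\Lambda)$ and $\tau_{\max}$ are Tjurina numbers in the class.
\cqd

It is known that $\tau$ is constant when $n_g=2$; see \cite{LP} for $g=2$ and \cite{AH} in general. Apart from $E_6$ and $E_8$, there are no other cases.

\begin{corollary}\label{constant}
The Tjurina number is constant in the equisingularity class of a singular plane branch if and only if $n_g=2$, $\Gamma=\langle3,4\rangle$ or $\Gamma=\langle3,5\rangle$.
\end{corollary}
\pf Put $j_0=A-2b=\beta_g+(e-2)v-2n$. Let $j>\beta_g$ and $d\in U_j$. Both $d$ and $A+j-d$ belong to $B_j+j$, so $b+j\leq d\leq A-b$. Hence $U_j=\emptyset$ for $j>\max\{\beta_g,j_0\}$.

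If $j_0\leq\beta_g$, then $\Lambda=\Lambda_{\beta_g+1}$ is not affected by the modification of Proposition \ref{bound}, and every branch has $\tau=\tau_{\max}$. If $j_0>\beta_g$, a modified branch has $U_{j_0}=V_{j_0}=\{A-b\}$, because $b\in B_j$ for all $j$. Choosing $V_{j_0}=\emptyset$ instead, we obtain a branch with $\tau=\tau_{\max}-1$.

So $\tau$ is constant if and only if $(e-2)v\leq2n$. This holds if $e=2$. If $e\geq3$, it forces $g=1$, since $v_2>2n$, and then $e=n=3$ and $v\in\{4,5\}$.
\cqd

\section{Final Remarks}

Theorem \ref{main} and Proposition \ref{fibers}(c) give a test, with no computation on power series, for deciding whether a set $\Lambda$ is the set of values of differentials of a branch with semigroup $\Gamma$:
\begin{enumerate}
\item Start with $n+\Gamma$ and apply the rule (\ref{rule}) for $j=\beta_1,\ldots,A$.
\item When $j$ is free, look for the components of $U_j$ that are not contained in $\Lambda$. If there is none, take $V_j=\emptyset$. If there is one, take it as $V_j$. If there are more, $\Lambda$ does not occur.
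\item If the process reaches the end, then $\Lambda$ occurs if and only if $\Lambda_{A+1}=\Lambda$. In that case Theorem \ref{moduli} describes its stratum.
\end{enumerate}

As an example, take $\Gamma=\langle6,9,19\rangle$, for which $(\beta_1,\beta_2)=(9,10)$, $\mu=42$ and $A=47$. After the two characteristic steps, the integers outside $\Lambda_{11}$ are
\[
3,0,-3,\ldots;\qquad13,10,7,\ldots;\qquad32,29,26,\ldots
\]
So $U_{11}=\{26,29,32\}$, with components $\{26,32\}$ and $\{29\}$. The only later nonempty set is $U_{17}=\{32\}$, which appears when $V_{11}=\{26,32\}$. We recover the four strata of \cite{HH2}, and Theorem \ref{tau} gives $\tau_{\max}=42-4-1=37$.

\begin{center}
\begin{tabular}{|c|c|l|c|c|}
\hline $V_{11}$ & $V_{17}$ & \hfil$\Lambda\setminus\Gamma$ & $J$ & $\tau$\\
\hline $\emptyset$ & $\emptyset$ & $16,22,26,29,32,35,41$ & $11,14,17$ & $35$\\
\hline $\{29\}$ & $\emptyset$ & $16,22,26,32,35,41$ & $14,17,23$ & $36$\\
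\hline $\{26,32\}$ & $\emptyset$ & $16,22,29,32,35,41$ & $14,17,20$ & $36$\\
\hline $\{26,32\}$ & $\{32\}$ & $16,22,29,35,41$ & $14,20,26$ & $37$\\
\hline
\end{tabular}
\end{center}

We close by showing that the structure of the strata found here does not extend to curves with arbitrarily many branches. Consider the ordinary $r$-fold points with ordered branches
\[
(t_k,\ a_kt_k+b_kt_k^2+\cdots),\qquad k=1,\ldots,r,
\]
where the $a_k$ are distinct and the series are truncated at a large order. As in \cite{HHR,HR}, let $\Lambda$ be the set of $r$-tuples of values of the differentials on the branches. It is determined by the ranks of finitely many matrices with entries polynomial in the coefficients. So it divides the parameter space into finitely many constructible strata.

\begin{proposition}\label{reducible}
Let $Z$ be an irreducible complex variety defined over $\mathbb Q$. For some $r$ and $m$, the closure of one of these strata is birational to $Z\times\C^m$.
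\end{proposition}
\pf Let $r\geq5$. A form has all its values $\geq3$ if and only if it is a constant multiple of $X\,dY-Y\,dX$ plus a form with coefficients in $(X,Y)^2$. The coefficients of $t_k^2\,dt_k$ in the pull-backs of these forms give the vectors $(cb_k+h(a_k))_k$, where $c\in\C$ and $h$ is any polynomial of degree at most $3$.

Let $l$ be the affine function with $l(a_1)=b_1$ and $l(a_2)=b_2$, and consider the points
\[
p_k=\Big(a_k,\ \frac{b_k-l(a_k)}{(a_k-a_1)(a_k-a_2)}\Big)\in\C^2,\qquad k\geq3 .
\]
The vectors above whose first two entries vanish have remaining entries $(a_k-a_1)(a_k-a_2)L(p_k)$, where $L$ is an arbitrary affine function on $\C^2$. Hence $\Lambda$ determines which triples of the points $p_k$ are collinear.

By Mn\"ev's universality theorem \cite{M,L}, there is a pattern of collinearities whose space of realizations by distinct points of the projective plane is irreducible and birational to the product of $Z$ with an affine space. The realizations in $\C^2$ with distinct abscissas form a dense open subset of it. The curves whose points $p_k$ have this pattern therefore form an irreducible variety birational to $Z\times\C^m$, for some $m$. This variety is a finite union of strata, and one of them is dense in it.
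\cqd

\end{document}
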